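\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Ao}{\mathring{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arccot}{arccot}

\begin{document}
\title[A Pinkall--Sterling theorem in every genus]{A quantitative Pinkall--Sterling theorem in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the failure of rotational symmetry of a closed embedded, or Alexandrov immersed, constant mean curvature surface of genus $g\geq 1$ in the three-sphere is bounded by a universal multiple of $g-1$. We use this to show that, outside a number of balls proportional to $g-1$, the surface consists of almost rotational necks. In the embedded case we deduce that the area is at most $Cg/\sqrt{1+H^2}$. For $g=1$ we recover the symmetry theorem of Andrews and Li.
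\end{abstract}

\maketitle

\section{Introduction}

Closed embedded surfaces of constant mean curvature (CMC) in the unit sphere $S^3\subset\RR^4$ are completely understood in genus zero and one. In genus zero they are round, by Hopf's argument. Brendle \cite{Br1} proved Lawson's conjecture that the Clifford torus is the only embedded minimal torus. Andrews and Li \cite{AL} then proved the conjecture of Pinkall and Sterling \cite{PS} that embedded CMC tori are rotational, and classified them.

The symmetry theorem has been extended to certain Weingarten tori \cite{Br3}, and to Alexandrov immersed CMC tori \cite{Br2,HKS}. In this paper we call $F:\Sigma\to S^3$ \emph{Alexandrov immersed} if $F$ extends to an immersion of a compact three-manifold $\Omega$ with $\partial\Omega=\Sigma$, and the mean curvature $H$ is non-negative in the convention that makes small balls mean convex. Every closed connected embedded CMC surface has this property. Some such hypothesis is needed, in view of Bobenko's tori \cite{Bo}.

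All of these results concern tori, and their proofs use the absence of umbilics. Surfaces of higher genus exist \cite{La}, and they cannot be rotational. Our purpose is to show that the symmetry theorem is nevertheless the case $g=1$ of a statement valid in every genus.

Let $A$ be the second fundamental form, $\lambda_1\geq\lambda_2$ the principal curvatures, $H$ their average, and $e_1$ a unit principal direction for $\lambda_1$. A CMC torus with $e_1\lambda_1=0$ is rotational \cite[Section 4]{AL}, so this derivative measures the failure of symmetry. Roughly speaking, an \emph{$\varepsilon$-neck} is an annulus of modulus comparable to $1/\varepsilon$ on which the immersion and its Hopf differential agree with those of a rotational CMC surface up to relative error $\varepsilon$. The precise definition is in Section \ref{sec:necks}.

\begin{theorem}\label{main}
Let $F:\Sigma\to S^3$ be a closed connected Alexandrov immersed surface of genus $g\geq1$ and constant mean curvature $H$. Put $\Lambda=\sqrt{1+H^2}$ and $n_g=\max\{1,3g-3\}$.
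\begin{enumerate}[label={(\roman*)}]
\item\label{i:ineq} We have
\[
\int_\Sigma\min\Big\{\big(e_1\log(\lambda_1-\lambda_2)\big)^2,\ 2+|A|^2\Big\}\leq 166\,\pi\,(g-1).
\]
\item\label{i:necks} Let $\varepsilon>0$. Outside at most $C_\varepsilon(g-1)$ intrinsic balls of radius $C_\varepsilon/\Lambda$, every point of $\Sigma$ is the centre of an $\varepsilon$-neck. These necks can be chosen so that each of their axes lies within distance $\varepsilon$ of one of at most $n_g$ great circles.
\item\label{i:circles} $F(\Sigma)$ lies within distance $C/\Lambda$ of the union of at most $n_g$ great circles and at most $C(g-1)$ points.
\item\label{i:area} If $F$ is an embedding, then $\operatorname{Area}(\Sigma)\leq Cg/\Lambda$.
\end{enumerate}
Here $C$ is an absolute constant, and $C_\varepsilon$ depends only on $\varepsilon$.
\end{theorem}

No bound on the area, the curvature or $H$ is assumed. When $g=1$, item \ref{i:ineq} says that $e_1\lambda_1=0$, which gives the symmetry theorems of \cite{AL} and \cite{Br2}. The linear growth in \ref{i:ineq} and in the number of balls in \ref{i:necks} is optimal, as is the dependence on $H$ in \ref{i:area}. Some truncation of the integrand in \ref{i:ineq} is necessary (see Remark \ref{rem:sharp}). We do not claim that the constant $166\pi$, or the dependence on $g$ in \ref{i:area}, is optimal, and we do not classify surfaces of higher genus.

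The closest relatives of \ref{i:necks} and \ref{i:circles} are the structure theorems for CMC surfaces in $\RR^3$ of Korevaar, Kusner and Solomon \cite{KKS} and Korevaar and Kusner \cite{KK}. Those rest on Alexandrov reflection, which we do not use. For $H=0$, item \ref{i:area} follows from the eigenvalue estimate of Choi and Wang \cite{CW}. Meeks and Tinaglia \cite{MT} bounded the area in terms of the genus in flat three-tori, for $H$ in a compact subinterval of $(0,\infty)$.

The proof starts from the interior ball curvature $\Phi$ of Andrews \cite{An} and Andrews, Langford and McCoy \cite{ALM}. The arguments in \cite{Br1,AL} apply the maximum principle to $(\Phi-H)/(\lambda_1-H)$, which is infinite at an umbilic. We integrate instead. In Section \ref{sec:integral} we show that the conformal metric $(\Phi-H)\,ds^2$ has non-positive curvature, so that the Gauss--Bonnet theorem controls every term which the maximum principle discards. A second inequality for the Hessian of $\Phi$ makes the estimate uniform as $H\to0$. Treating $\Phi$ as a semiconvex function, and combining two such inequalities in an integral estimate, are ideas from Brendle's work on mean curvature flow \cite{Br4}.

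In Section \ref{sec:necks} we pass from integral to pointwise information by an induction on scales, modelled on Perelman's \cite[\S12]{Pe}. In Section \ref{sec:flux} we locate the necks by means of the flux, as in \cite{KKS}.

\section{The interior ball curvature}\label{sec:balls}

Throughout, $\Sigma=\partial\Omega$ is as in Theorem \ref{main}, and $\Omega$ has the metric pulled back by $F$. Let $\nu$ be the outward normal, $A=d\nu$, $\Ao=A-HI$ and $\mu=\lambda_1-H$. The Gauss curvature is $K=1+H^2-\mu^2$. The tensor $\Ao$ is divergence free, and is the real part of a holomorphic quadratic differential, which is not identically zero because $g\geq1$. If the umbilics $p_i$ are zeros of order $n_i$, then
\begin{equation}\label{eq:simons}
\Delta\log\mu=2K+2\pi\sum_i n_i\delta_{p_i},\qquad 2\pi\sum_i n_i=M:=8\pi(g-1).
\end{equation}

Let $r(x)$ be the distance from $x\in\Sigma$ to its cut point along the inward normal geodesic. We use the standard properties of this function. It is positive and continuous, and is at most the focal distance $\arccot\lambda_1(x)\leq\pi/2$. If it is less than the focal distance, the cut point has a second nearest point on $\Sigma$. Let $B_x\subset\Omega$ be the open ball of radius $r(x)$ about the cut point. Then $F$ maps $\overline{B}_x$ injectively onto a round ball. The \emph{interior ball curvature} is $\Phi=\cot r\geq\lambda_1$.

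If $\Phi(x)=H$, then $\Sigma$ agrees with $\partial B_x$ near $x$ by the strong maximum principle, which is impossible because umbilics are isolated. We may therefore define continuous functions
\[
W=\Phi-H>0,\qquad \zeta=\frac{\mu}{W}\in[0,1],\qquad q=1-\zeta^2 .
\]
The open set $U=\{\Phi>\lambda_1\}=\{\zeta<1\}$ contains the umbilics. As in \cite{AL}, the function
\[
Z(x,y)=\frac{\Phi(x)}2|F(y)-F(x)|^2+\langle F(y)-F(x),\nu(x)\rangle
\]
is negative exactly when $F(y)\in F(B_x)$.

\begin{lemma}\label{lem:semiconvex}
For $\bar x\in\Sigma$ and $\bar y\in\Sigma\cap\overline{B}_{\bar x}$ we have $Z\geq0$ near $(\bar x,\bar y)$. The function $\Phi$ is locally semiconvex on $U$, and $e_1\lambda_1=0$ on $\Sigma\setminus U$.
\end{lemma}

\begin{proof}
Extend $F$ as an immersion to a collar attached to $\Omega$. Being injective on $\overline{B}_{\bar x}$, it is injective on a compact neighbourhood $O$ of this set. For $x$ near $\bar x$ we have $\overline{B}_x\subset O$. Since $B_x$ does not meet $\Sigma$, it follows that $Z(x,y)\geq0$ for all $y\in O\cap\Sigma$. For $y\ne x$ this means
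\[
\Phi(x)\geq\phi(x,y):=\frac{2\langle F(x)-F(y),\nu(x)\rangle}{|F(x)-F(y)|^2}.
\]
Suppose that $\bar x\in U$. For each $x$ near $\bar x$, equality holds for some $y\in O\cap\Sigma$. These points $y$ stay away from $\bar x$, because $\limsup\phi\leq\lambda_1(\bar x)<\Phi(\bar x)$ as $x,y\to\bar x$. So $\Phi$ is locally the supremum of a family of functions bounded in $C^2$, and is semiconvex.

If $\bar x\notin U$, let $\gamma$ be the geodesic with $\gamma'(0)=e_1(\bar x)$. Then $0\leq Z(\bar x,\gamma(t))=-\frac16(e_1\lambda_1)t^3+O(t^4)$, as in \cite{Br1,AL}. Hence $e_1\lambda_1=0$ at $\bar x$.
\end{proof}

\section{Integral estimates for the interior ball curvature}\label{sec:integral}

On $U$ put $T=\Ao/W$, so that $T^2=\zeta^2I$, and define
\[
D=\Phi I-A=W(I-T),\qquad \tau=D^{-1}\nabla\Phi,\qquad k=\tfrac12(1+\Phi^2+|\tau|^2),
\]
\begin{equation}\label{eq:P}
P=\nabla^2\Phi-D\tau\otimes\tau-\tau\otimes D\tau+\nabla_\tau A-D(\Phi A+I).
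\end{equation}
By semiconvexity, $\Phi$ is locally Lipschitz, $\tau$ has locally bounded variation, and $P$ is a measure with values in symmetric tensors whose singular part is non-negative. By Alexandrov's theorem \cite[Chapter 6]{EG}, $\Phi$ has a second order Taylor expansion almost everywhere, with Hessian equal to the density of the absolutely continuous part of $\nabla^2\Phi$. The next proposition is the two-point computation of \cite{Br1,AL}, carried out for the full Hessian.

\begin{proposition}\label{prop:hessian}
As measures on $U$,
\begin{equation}\label{eq:Pineq}
\tr P\geq0,\qquad \frac qW\big\langle (I+T)^2,P\big\rangle\geq-4\,\frac{\tr P}{W}-kq^2\zeta^2 .
\end{equation}
\end{proposition}

\begin{proof}
Both inequalities are clear for the singular part. Let $x\in U$ be a point where $\Phi$ has a second order expansion. Choose $y\neq x$ in $\Sigma\cap\overline B_x$, so that $Z$ has a local minimum equal to zero at $(x,y)$. Write $\xi=F(y)-F(x)$, and let $e_i$ be an orthonormal frame at $x$. Then
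\[
0=Z_{x_i}=\tfrac12|\xi|^2\nabla_i\Phi-D_{il}\langle\xi,e_l\rangle .
\]
Together with $Z=0$ and $|F|=1$, this gives $2\xi/|\xi|^2=\tau-\Phi\nu(x)-F(x)$. Taking norms, we find $k=2/|\xi|^2$.

The surface is tangent to $\partial B_x$ at both $x$ and $y$. So reflection in $\xi^\perp$ takes $\nu(x)$ to $\nu(y)=\nu(x)+\Phi\xi$, and takes $e_i$ to an orthonormal frame $e_i'=e_i-\tau_i\xi$ at $y$. Let $A'$ be the matrix of $A(y)$ in this frame, and put $D'=\Phi(x)I-A'$. In the corresponding normal coordinates,
\begin{gather*}
\partial_{x_j}\langle\xi,e_l\rangle=-\delta_{jl}+k^{-1}(\Phi A+I)_{jl},\\
\langle\xi,e_j'\rangle=-k^{-1}\tau_j,\qquad
\langle e_j',e_l\rangle=\delta_{jl}-k^{-1}\tau_j\tau_l .
\end{gather*}
Using these and the Codazzi equations, we obtain
\[
Z_{xx}=k^{-1}P+D,\qquad Z_{xy}=-D,\qquad Z_{yy}=D'.
\]
The Hessian of $Z$ is non-negative. Hence $D'\geq0$, and for every symmetric matrix $Y$,
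\[
k^{-1}P+D-DY-YD+YD'Y\geq0 .
\]
Since $H$ is constant, $E=D-D'$ is trace free, so $E^2=\eta^2I$ for some $\eta\geq0$. Also $\tr D'=2W$, so $D'\leq2WI$. The choice $Y=I+E/(2W)$ gives
\[
k^{-1}P\geq E+\frac{E^2}{W}-\frac{ED'E}{4W^2}\geq E+\frac{\eta^2}{2W}I .
\]
Therefore $\tr P\geq k\eta^2/W$, and $\langle(I+T)^2,P\rangle\geq2k\langle T,E\rangle\geq-4k\zeta\eta$. The result follows, since $4q\zeta\eta/W\leq4\eta^2/W^2+q^2\zeta^2$.
\end{proof}

Write $u=\log W$ and $v=u-\log\mu=-\log\zeta\geq0$. On $U$ we have $\nabla u=(I-T)\tau$.

\begin{corollary}\label{cor:sigma}
The distribution $\sigma=\Delta u-2K$ is a non-negative measure on $\Sigma$ of total mass $M$. On $U$,
\begin{gather}
\sigma=q\,(|\tau|^2+2HW)+\frac{\tr P}W,\label{eq:sigma}\\
\dv\big(q^2(I+T)\tau\big)\geq\tfrac12q^2(2+|A|^2)-4\sigma-3|\nabla q|^2.\label{eq:div}
\end{gather}
\end{corollary}

\begin{proof}
Taking the trace of \eqref{eq:P} and using $\nabla H=0$ gives
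\[
\Delta u=2\langle(I-T)\tau,\tau\rangle-|(I-T)\tau|^2+\tr\big((I-T)(\Phi A+I)\big)+\frac{\tr P}W .
\]
The first two terms add up to $q|\tau|^2$. Moreover
\begin{equation}\label{eq:traces}
\tr\big((I\pm T)(\Phi A+I)\big)=2+2\Phi H\pm2\Phi W\zeta^2 .
\end{equation}
With the minus sign this equals $2K+2HWq$, which proves \eqref{eq:sigma}. In particular $\sigma\geq0$ on $U$.

Away from the umbilics, $\sigma=\Delta v$ by \eqref{eq:simons}. There $v$ is continuous, non-negative, and subharmonic where it is positive, so it is subharmonic. Thus $\sigma\geq0$ on all of $\Sigma$, and its mass is $-2\int K=M$.

To prove \eqref{eq:div}, differentiate $D\tau=\nabla\Phi$ and compare with \eqref{eq:P}:
\[
\nabla_j\tau_l=\tau_l\tau_j+(\Phi A+I)_{lj}+(D^{-1}P)_{lj}.
\]
We have $\dv T=-T\nabla u$ and $D^{-1}=(I+T)/(Wq)$. With the plus sign, \eqref{eq:traces} is at least $2+2H^2+2\mu^2=2+|A|^2$. Hence
\[
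\dv\big((I+T)\tau\big)\geq(1+\zeta^2)|\tau|^2+2+|A|^2+\frac{\langle(I+T)^2,P\rangle}{Wq}.
\]
Since $\Phi\zeta\leq\mu+H$, we have $2k\zeta^2\leq2+|A|^2+\zeta^2|\tau|^2$. So \eqref{eq:Pineq} and \eqref{eq:sigma} show that the left side of \eqref{eq:div} is at least
\[
\tfrac12q^2(2+|A|^2)-4\sigma+\big(1+\tfrac12\zeta^2\big)q^2|\tau|^2-2(1+\zeta)\,q|\tau||\nabla q| .
\]
The sum of the last two terms is at least $-3|\nabla q|^2$, because $(1+\zeta)^2\leq3(1+\frac12\zeta^2)$.
\end{proof}

We can now prove the main result of this section. For $g=1$ its first inequality says that $\Phi=\lambda_1$, which is the central step in \cite{Br1} and \cite{AL}.

\begin{theorem}\label{thm:integral}
We have
\[
\int_\Sigma q^2(2+|A|^2)\leq112\pi(g-1),\qquad
\int_\Sigma\zeta\,(e_1\log\mu)^2\leq12\pi(g-1).
\]
\end{theorem}

\begin{proof}
Let $\psi$ be a non-decreasing Lipschitz function on $[0,\infty)$, equal to $0$ near $0$ and to $1$ near infinity. Then $\psi(v)$ is Lipschitz, has compact support in $U$, and equals $1$ near the umbilics. Testing $\Delta v=\sigma-2\pi\sum n_i\delta_{p_i}$ against it gives
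\[
\int_U\psi'(v)|\nabla v|^2+\int_U\psi(v)\,d\sigma=M .
\]
Approximating $\psi(v)=1-e^{-pv}$ by such functions and using Fatou's lemma, we get
\begin{equation}\label{eq:energy}
p\int_U\zeta^p|\nabla v|^2+\int_U(1-\zeta^p)\,d\sigma\leq M\qquad(p>0).
\end{equation}
The case $p=4$ gives $\int_U|\nabla q|^2\leq M$. Also $\int_Uq|\tau|^2\leq M$ by \eqref{eq:sigma}.

Next test \eqref{eq:div} against $\min\{1,(q/t-1)_+\}$, which has compact support in $U$. The left side contributes at most $4\int_{\{t<q<2t\}}q|\tau||\nabla q|$, and this tends to zero as $t\to0$. Therefore
\[
\int_\Sigma q^2(2+|A|^2)\leq 8M+6M=112\pi(g-1).
\]

Finally, $e_1\log\mu$ vanishes outside $U$ by Lemma \ref{lem:semiconvex}, and equals $(1-\zeta)\langle\tau,e_1\rangle-e_1v$ on $U$. Since $2\zeta\leq1+\zeta$,
\[
\zeta(e_1\log\mu)^2\leq\tfrac32\zeta|\nabla v|^2+3\zeta(1-\zeta)^2|\tau|^2
\leq\tfrac32\big(\zeta|\nabla v|^2+(1-\zeta)q|\tau|^2\big).
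\]
By \eqref{eq:sigma} and the case $p=1$ of \eqref{eq:energy}, the integral is at most $\frac32M$.
\end{proof}

For the next section we collect these estimates in a single measure. The case $p=1$ of \eqref{eq:energy} bounds the Lipschitz functions $\min\{\zeta,1-t\}$ in $W^{1,2}(\Sigma)$. So $\zeta\in W^{1,2}(\Sigma)$, with $\int|\nabla\zeta|^2\leq M$. Put $\kappa=\sqrt{1+\lambda_1^2}\geq\Lambda$, and define
\[
m=\sigma+\Big(|\nabla\zeta|^2+\zeta(e_1\log\mu)^2+q^2\kappa^2+\zeta q^2|\nabla\log\mu|^2\Big)\,d\mathrm{Area}.
\]
Since $|\nabla\log\mu|^2\leq8|\tau|^2+2|\nabla v|^2$ on $U$, we have
\begin{equation}\label{eq:mass}
m(\Sigma)\leq27M .
\end{equation}

\section{Approximate rotational symmetry}\label{sec:necks}

Near a point which is not an umbilic, and for any $c>0$, there are coordinates in which
\begin{equation}\label{eq:natural}
ds^2=e^{2w}(d\theta^2+dt^2),\qquad\Ao=c\,(d\theta^2-dt^2).
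\end{equation}
Given $c$ and the orientation, they are unique up to translation and a change of sign. In these coordinates $\mu=ce^{-2w}$, and the Gauss equation is
\begin{equation}\label{eq:gauss}
w_{\theta\theta}+w_{tt}+\Lambda^2e^{2w}-c^2e^{-2w}=0 .
\end{equation}
Define $\beta=(\kappa^2+\frac14|\nabla\log\mu|^2)^{1/2}$. Then
\begin{equation}\label{eq:first}
e^{2w}\beta^2=w_\theta^2+w_t^2+\Lambda^2e^{2w}+2Hc+c^2e^{-2w}.
\end{equation}

Suppose that $w$ depends only on $t$. Then \eqref{eq:first} is a first integral of \eqref{eq:gauss}. Suppose also that its value is $1$. Then $n=e^wF+w'e_2+\lambda_1e^w\nu$ is a unit vector, and the frame equations give $\partial_\theta e_1=-n$ and $\partial_\theta n=e_1$, while the directions orthogonal to $e_1$ and $n$ stay fixed. By Bonnet's theorem, the data \eqref{eq:natural} therefore define a CMC immersion $F_0:(\RR/2\pi\ZZ)\times\RR\to S^3$ with
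\[
F_0(\theta+\alpha,t)=R_\alpha F_0(\theta,t),
\]
where $R_\alpha$ is the rotation through angle $\alpha$ about a great circle. We call $F_0$ a \emph{model}, and this great circle its \emph{axis}. The orbit at height $t$ is a circle of radius $e^{w(t)}=1/\beta\leq1/\Lambda$ in $\RR^4$, and $|w'|\leq1$.

We say that $x\in\Sigma$ is the \emph{centre of an $\varepsilon$-neck} if there are a model $F_0$ with the same mean curvature, and an immersion $\iota:(\RR/2\pi\ZZ)\times[-1/\varepsilon,1/\varepsilon]\to\Sigma$ with $\iota(0,0)=x$, such that
\[
\|F\circ\iota-F_0\|_{C^2}\leq\varepsilon b,\qquad\|\iota^*\Ao-c\,(d\theta^2-dt^2)\|_{C^2}\leq\varepsilon c .
\]
Here $b=e^{w(0)}$ is the \emph{radius} of the neck, and the norms are taken in the coordinates $(\theta,t)$. The second condition is relative to the size of $\Ao$, so it remains restrictive where $\Sigma$ is almost umbilic.

The aim of this section is the following.

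\begin{theorem}\label{thm:neck}
For each $\varepsilon>0$ there are $L,\delta>0$, depending only on $\varepsilon$, with the following property. If the intrinsic ball $B(x,L/\Lambda)$ has $m$-measure at most $\delta$, then $x$ is the centre of an $\varepsilon$-neck.
\end{theorem}

We will use the following limits. Let $\Sigma_j$ be surfaces as in Theorem \ref{main}, with any genera and mean curvatures. Let $x_j\in\Sigma_j$ and $0<s_j\leq1$. Suppose that
\begin{equation}\label{eq:hyp}
m(B(x_j,s_j))\to0,\qquad\sup_j\sup_{B(x_j,as_j)}s_j\kappa<\infty\quad\text{for each }a<1 .
\end{equation}
Since $|\lambda_2|\leq\lambda_1$, the balls $B(x_j,s_j)$, dilated by $1/s_j$, are locally graphs with uniform bounds on all derivatives. A subsequence therefore converges smoothly, as pointed immersions, to a connected CMC surface $B_\infty$ in the space form of curvature $\lim s_j^2$. We regard functions on $\Sigma_j$ as functions on compact subsets of $B_\infty$. The measure $m$ is unchanged by the dilation, provided $\kappa$ is replaced by $s_j\kappa$. By the Poincar\'e inequality, a further subsequence of $\zeta_j$ converges in $L^2_{\mathrm{loc}}$ to a constant $\zeta_\infty$.

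\begin{lemma}\label{lem:limit}
Suppose that $\zeta_\infty=1$. Then $\zeta_j\to1$ locally uniformly. Along a subsequence, $\log\mu_j-\log\mu_j(x_j)$, the principal directions, and $s_j^2\beta_j^2$ converge smoothly on compact sets. Their limits $f$, $e_1$ and $\beta_\infty^2$ satisfy $e_1f=0$, and $\beta_\infty^2e^{-f}$ is constant.
\end{lemma}

\begin{proof}
Work in smoothly converging conformal coordinate discs. Let $G_j\geq0$ be the Green potential of $\sigma_j$, so that $\Delta G_j=-\sigma_j$ and $G_j\to0$ in $L^1$. The function $h_j=v_j+G_j$ is non-negative, tends to zero in measure, and satisfies $\Delta h_j=-2\pi\sum n_i\delta_{p_i}$. The weak Harnack inequality for superharmonic functions gives $h_j\to0$ in $L^1_{\mathrm{loc}}$. So $\Delta h_j\to0$ as distributions, and each compact set is free of umbilics for large $j$. The functions $h_j$ are then harmonic and tend to zero locally uniformly. Since $0\leq v_j\leq h_j$, the first claim follows. It also follows that
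\begin{equation}\label{eq:e1small}
\int(e_1\log\mu_j)^2\to0\quad\text{on compact sets.}
\end{equation}

We claim that $s_j|\nabla\log\mu_j|$ is locally bounded. If it is unbounded on some compact disc, maximise its product with the distance to the boundary of a slightly larger disc. Dilate again at the maximum point, so that the gradient has length one there. The metrics converge to the Euclidean plane, and the gradients are at most $2$ on larger and larger discs. The tensors $\Ao_j$, normalised at the base points, subconverge smoothly to $\operatorname{Re}(e^{h}dz^2)$, where $h$ is entire, $|h'|\leq2$ and $|h'(0)|=1$. Thus $h'$ is a non-zero constant. In the limit, $e_1\log\mu=\operatorname{Re}(h'e^{-i\operatorname{Im}h/2})$, which is not identically zero. This contradicts \eqref{eq:e1small}, which is invariant under dilation.

Hence the tensors $\Ao_j$, normalised at $x_j$, subconverge smoothly to the real part of a holomorphic quadratic differential without zeros. This gives the asserted convergence, and $e_1f=0$ by \eqref{eq:e1small}. In coordinates \eqref{eq:natural} for the limiting differential, $w=-f/2+\text{const}$ depends only on $t$. Equations \eqref{eq:gauss} and \eqref{eq:first} pass to the limit with rescaled constant coefficients, some of which may vanish. So $e^{2w}\beta_\infty^2$ is constant.
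\end{proof}

To apply this lemma we must exclude concentration of curvature at much smaller scales. Define
\[
\rho(x)=\min_{z\in\Sigma}\Big(\dist(x,z)+\frac1{\kappa(z)}\Big).
\]
This function is positive and $1$-Lipschitz, and $\rho\leq1/\kappa\leq1/\Lambda$. Call a point \emph{good} if at that point
\[
\zeta\geq\tfrac12,\qquad\beta\rho\geq\tfrac12,\qquad|\nabla(1/\beta)|\leq2 .
\]

\begin{lemma}\label{lem:good}
There is an absolute constant $\delta_0>0$ such that $x$ is good whenever $m(B(x,2\rho(x)))\leq\delta_0$.
\end{lemma}

\begin{proof}
Otherwise there are points $x_j\in\Sigma_j$ which are not good, such that $m(B(x_j,2\rho(x_j)))\to0$. If $B(x_j,\rho(x_j))$ contains a point which is not good and has $\rho<\rho(x_j)/2$, replace $x_j$ by that point, and repeat. The process stops because $\Sigma_j$ is compact, and all the balls used lie in the original $B(x_j,2\rho(x_j))$. So, with $s_j=\rho(x_j)$, we may assume that $m(B(x_j,s_j))\to0$ and that every point of $B(x_j,s_j)$ with $\rho<s_j/2$ is good. On $B(x_j,as_j)$ we have $s_j\kappa\leq1/(1-a)$, so \eqref{eq:hyp} holds.

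Let $z_j$ attain the minimum defining $\rho(x_j)$. After passing to a subsequence there are two cases.

Suppose that $\dist(x_j,z_j)\leq\frac34s_j$. Then $s_j\kappa(z_j)\geq1$, so the limit of $s_j\kappa$ is positive on an open set. The term $q^2\kappa^2$ in $m$ forces $\zeta_\infty=1$.

Suppose instead that $\dist(x_j,z_j)>\frac34s_j$. Let $y_j$ be the point at distance $\frac34s_j$ from $x_j$ on a shortest geodesic to $z_j$. Then $\rho(y_j)\leq s_j/4$, so all points of $B(y_j,s_j/8)$ are good. On this ball $\zeta\geq\frac12$ and $s_j\beta\geq1$. Since $m\geq\zeta q^2\beta^2\,d\mathrm{Area}$, again $\zeta_\infty=1$.

In both cases Lemma \ref{lem:limit} applies, and $\beta_\infty\geq1$ at some point within distance $\frac34$ of the base point. Thus $\beta_\infty$ is a positive multiple of $e^{f/2}$, and
\[
|\nabla(1/\beta_\infty)|=\frac{|\nabla f|}{2\beta_\infty}\leq1 .
\]
So $1/\beta_\infty\leq\frac74$ at the base point. Hence $x_j$ is good for large $j$, a contradiction.
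\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neck}]
Suppose that $L_j\to\infty$ and $m(B(x_j,L_j/\Lambda_j))\to0$. It suffices to show that, along a subsequence, $x_j$ is the centre of an $\varepsilon$-neck.

\emph{Step 1: large coordinate charts.} By Lemma \ref{lem:good}, every point of $B(x_j,(L_j-2)/\Lambda_j)$ is good. Since $\beta\geq\Lambda_j$, the ball of radius $R$ about $x_j$ in the metric $\beta^2ds^2$ lies in $B(x_j,R/\Lambda_j)$. Fix $R$, let $y_j$ be any point of the former ball, and put $s_j=1/(4\beta(y_j))$. On $B(y_j,s_j)$ we have $\frac16\leq s_j\beta\leq\frac12$ and $\zeta\geq\frac12$. So \eqref{eq:hyp} holds at $y_j$, and $\zeta_\infty=1$. As $y_j$ was arbitrary, Lemma \ref{lem:limit} shows that, uniformly on the ball of radius $R$,
\[
\zeta\to1,\qquad\beta^{-1}e_1\log\mu\to0,\qquad\beta^{-1}|\nabla\log(\beta^2/\mu)|\to0 .
\]
It also shows that $\beta^{-l}|\nabla^l\log\mu|$ is bounded there for each $l\geq1$.

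Put $b_j=1/\beta(x_j)$ and $c_j=\mu(x_j)b_j^2$. On each of these balls, the flat metric $c_j^{-1}\mu\,ds^2$ equals $(1+o(1))\beta^2ds^2$. Its exponential map $X_j$ at $x_j$ is therefore defined on discs exhausting $\RR^2$. It gives coordinates \eqref{eq:natural} with $c=c_j$ and $e^{w_j(0)}=b_j$. A subsequence of $w_j-w_j(0)$ converges smoothly on compact sets to a function of $t$ alone.

\emph{Step 2: the model.} Let $w_j^0(t)$ be the solution of \eqref{eq:gauss} with $w_j^0(0)=w_j(0)$ and $(w^0_j)'(0)=\pm|dw_j(0)|$, where the sign is that of $\partial_tw_j(0)$. Its first integral \eqref{eq:first} equals $1$, so it defines a model $F_j^0$. We give this model the same position and frame at the origin as $F\circ X_j$. The numbers $\Lambda_jb_j$ and $c_j/b_j$ are at most $1$. By uniqueness for the limiting ordinary differential equation, $w_j-w_j^0\to0$ smoothly on compact sets. The orthonormal frames of the two immersions therefore satisfy linear systems with bounded coefficients whose difference tends to zero. It follows that
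\begin{equation}\label{eq:close}
b_j^{-1}\big(F\circ X_j-F_j^0\big)\to0\quad\text{smoothly on compact subsets of }\RR^2 .
\end{equation}

\emph{Step 3: the chart closes up in $\Sigma$.} Let $Q(z,\ell)\in\Omega$ be the point at distance $\ell$ along the inward normal geodesic from $X_j(z)$. Along the segment $[0,2\pi]\times\{0\}$, both $\Phi$ and $\lambda_1$ equal $(1+o(1))\lambda_1(x_j)$. Let $\ell_j<\pi/2$ be the minimum of the cut distance along this segment. Then the focal distance $a=\arccot\lambda_1$ satisfies $a-\ell_j=o(\ell_j)$, and $\sin a=1/\kappa\geq(1-o(1))b_j$. In particular $\ell_j\geq(1-o(1))b_j$.

The curve $\theta\mapsto Q((\theta,0),\ell_j)$ has speed $e^{w_j}\sin(a-\ell_j)/\sin a=o(\ell_j)$. So the balls $B,B'\subset\Omega$ of radius $\ell_j$ about its initial and final points overlap. Each is mapped injectively by $F$ onto a convex set. The intersection of the two images is connected, so $F$ is injective on $B\cup B'$.

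By \eqref{eq:close}, the points $Q(0,b_j/10)\in B$ and $Q((2\pi,0),b_j/10)\in B'$ have images at distance $o(b_j)$. Near $(0,\frac1{10})$, the map $(z,s)\mapsto b_j^{-1}F(Q(z,b_js))$ has uniformly non-degenerate differential and bounded second derivatives. So there are $z_j\to0$ and $t_j\to\frac1{10}$ such that $Q(z_j,b_jt_j)$ and $Q((2\pi,0),b_j/10)$ have the same image. The first of these lies in $B$, because $B$ contains the ball of radius $b_j/10$ about $Q(0,b_j/10)$. Hence they are the same point of $\Omega$. This point comes before the cut point on both normal geodesics, so $X_j(z_j)=X_j(2\pi,0)$.

The germs of $X_j$ at $z_j$ and at $(2\pi,0)$ are both coordinates of the form \eqref{eq:natural}. By \eqref{eq:close} they differ by a translation, with no change of sign. Since $X_j$ is a local isometry of flat metrics, we conclude that $X_j(z+\omega_j)=X_j(z)$ wherever both sides are defined, where $\omega_j=(2\pi,0)-z_j$. For large $j$, the map $\iota(\theta,t)=X_j\big(\theta\omega_j/2\pi+(0,t)\big)$ defines an $\varepsilon$-neck.
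\end{proof}

\section{Flux and the axes of the necks}\label{sec:flux}

The one-form $F\wedge d(\nu-HF)$, with values in bivectors of $\RR^4$, is closed. Indeed its differential on $(e_1,e_2)$ is $-\mu\,e_1\wedge e_2-\mu\,e_2\wedge e_1=0$. So the flux
\[
\Xi(\gamma)=\int_\gamma F\wedge d(\nu-HF)
\]
depends only on the homology class of a loop $\gamma$. Up to Hodge duality, this is the usual flux of Killing fields (compare \cite{KKS}). The \emph{central loop} of a neck is $\theta\mapsto\iota(\theta,0)$.

\begin{proposition}\label{prop:axes}
There are absolute constants $\varepsilon_0,C>0$ with the following property. If $\varepsilon\leq\varepsilon_0$, there is a set of at most $n_g$ great circles such that each $\varepsilon$-neck in $\Sigma$ satisfies, for one of these circles $\Gamma$,
\[
\dist(F(x),\Gamma)\leq Cb,\qquad \dist(p,\Gamma)\leq C\varepsilon\quad\text{for all $p$ on its axis.}
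\]
Here $x$ and $b$ are the centre and the radius of the neck.
\end{proposition}

\begin{proof}
Let $\gamma$ be the central loop of an $\varepsilon$-neck. It is simple if $\varepsilon$ is small. Let $p_0=F(x)$, and let $V=\partial_\theta(\nu-HF)=dF(\Ao\gamma')$. Since $\int V\,d\theta=0$,
\[
\Xi(\gamma)=\int_0^{2\pi}(F-p_0)\wedge V\,d\theta .
\]
For the model, $V=cb^{-2}\partial_\theta F_0$ and the integral is $2\pi c\,\mathbf a\wedge\mathbf b$, where $\mathbf a,\mathbf b$ is an orthonormal basis of the plane orthogonal to the axis. Hence
\begin{equation}\label{eq:flux}
|\Xi(\gamma)-2\pi c\,\mathbf a\wedge\mathbf b|\leq C\varepsilon c .
\end{equation}
In particular $\gamma$ is not null-homologous.

Regard $\Xi=\Xi(\gamma)$ as a skew-symmetric matrix. By \eqref{eq:flux}, $|\Xi p|\leq C\varepsilon c$ for $p$ on the axis. Also $\langle p_0,F-p_0\rangle=-\frac12|F-p_0|^2$ and $\langle p_0,V\rangle=\langle p_0-F,V\rangle$, while $|F-p_0|\leq Cb$ and $|V|\leq Cc/b$. So $|\Xi p_0|\leq Ccb$. By \eqref{eq:flux} again, $\Xi$ has two orthogonal invariant planes, on which its norms are at least $\pi c$ and at most $C\varepsilon c$ respectively. Let $\Gamma$ be the great circle in the second plane. It depends only on $\pm\Xi$, and $\dist(p,\Gamma)\leq C|\Xi p|/c$ for all $p\in S^3$. This gives both inequalities.

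It remains to show that central loops lie in at most $n_g$ homology classes up to sign. Suppose that $\gamma$ meets another central loop $\tilde\gamma$. Each of them is tangent to $e_1$ up to an angle $O(\varepsilon)$, and has length $2\pi(1+O(\varepsilon))/\beta$, with $\beta$ evaluated at any of its points. Lift $\tilde\gamma$ through the immersion $\iota$ of the first neck, starting from a common point. The lift is almost horizontal. It stays within $O(\varepsilon)$ of $\{t=0\}$, and after one turn it ends within $O(\varepsilon)$ of its starting point. Since $F\circ\iota$ is injective on discs of a fixed radius centred on $\{t=0\}$, the lift is closed. Thus $\tilde\gamma$ is homologous to $\pm\gamma$.

Central loops whose classes are different up to sign are therefore disjoint, essential and non-isotopic. A surface of genus $g$ carries at most $n_g$ such curves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
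\ref{i:ineq} We have $\zeta+q^2\geq\zeta+(1-\zeta)^2\geq\frac34$. So the integrand is at most
\[
\tfrac43\big(\zeta(e_1\log\mu)^2+q^2(2+|A|^2)\big).
\]
Theorem \ref{thm:integral} bounds the integral by $\frac43\cdot124\pi(g-1)\leq166\pi(g-1)$.

\ref{i:necks} Take $L$ and $\delta$ from Theorem \ref{thm:neck}. Among the points which are not centres of $\varepsilon$-necks, choose a maximal set with mutual distances at least $2L/\Lambda$. The balls of radius $L/\Lambda$ about these points are disjoint, and each has $m$-measure greater than $\delta$. By \eqref{eq:mass} there are at most $27M/\delta$ of them. The balls of twice the radius cover all points which are not centres. To obtain the statement about the axes, run this argument with $\varepsilon$ replaced by a sufficiently small number, and apply Proposition \ref{prop:axes}.

\ref{i:circles} Apply \ref{i:necks} and Proposition \ref{prop:axes} with $\varepsilon=\varepsilon_0$, and recall that every neck has radius $b\leq1/\Lambda$.

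\ref{i:area} Write $|\cdot|$ for area. By Gauss--Bonnet, $\int\mu^2=\Lambda^2|\Sigma|+4\pi(g-1)$. This and Theorem \ref{thm:integral} give
\[
|\{\mu>2\Lambda\}|\leq\frac{|\Sigma|}4+\frac{\pi(g-1)}{\Lambda^2},\qquad
|\{\zeta<\tfrac12\}|\leq\frac{100\pi(g-1)}{\Lambda^2}.
\]
On the rest of $\Sigma$ we have $\lambda_1\leq3\Lambda$ and $\Phi\leq5\Lambda$. There the inward normal exponential map is injective up to depth $1/(6\Lambda)$, and its Jacobian $\prod_i(\cos s-\lambda_i\sin s)$ is at least $\frac15$. Therefore
\begin{equation}\label{eq:areavol}
\tfrac34|\Sigma|\leq30\Lambda\operatorname{Vol}(\Omega)+101\pi(g-1)\Lambda^{-2}.
\end{equation}
If $F$ is an embedding, we may take $\Omega$ to be a region in $S^3$. Each of its points lies within distance $\arccot H\leq\pi/(2\Lambda)$ of $\Sigma$. By \ref{i:circles},
\[
\operatorname{Vol}(\Omega)\leq Cn_g\Lambda^{-2}+C(g-1)\Lambda^{-3}\leq Cg\Lambda^{-2}.
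\]
Substituting this in \eqref{eq:areavol} completes the proof.
\end{proof}

\begin{remark}\label{rem:sharp}
At distance $s$ from an umbilic of order $n$, the vector $\nabla\log\mu$ is asymptotically radial, of length $n/s$, while $e_1$ turns with index $-n/2$. So $\int(e_1\log\mu)^2=\infty$ whenever $g\geq2$. Thus the integrand in \ref{i:ineq} has to be truncated, and the integral in \ref{i:ineq} is positive for $g\geq2$.

Now let $\Omega$ be a handlebody bounded by Lawson's embedded minimal surface of genus two \cite{La}. A cyclic cover of $\Omega$ of degree $g-1$ is bounded by an Alexandrov immersed surface of genus $g$, and the integral in \ref{i:ineq} is multiplied by $g-1$. A ball of fixed radius in such a cover contains a bounded number of umbilics, and no umbilic is the centre of an $\varepsilon$-neck when $\varepsilon$ is small. So the linear growth in \ref{i:ineq}, and in the number of balls in \ref{i:necks}, cannot be improved.

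Finally, the Clifford torus of mean curvature $H$ has area $2\pi^2/\Lambda$, so the dependence on $H$ in \ref{i:area} is sharp.
\end{remark}

\end{document}
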